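# The Pieri rule for symplectic and orthogonal flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a positive combinatorial rule for multiplying any Schubert class of a flag variety of type B, C or D by a special Schubert class pulled back from any isotropic Grassmannian. The rule counts monotone chains in the Bruhat order. This solves the Pieri problem for the classical groups. We also prove a Graham-positive equivariant version and a version for Chern–Schwartz–MacPherson classes.

## 1. Introduction

### Previous results

For the flag variety of $GL_n$, the Pieri rule is due to Lascoux–Schützenberger [LSc] and Sottile [So]. It has been extended to equivariant cohomology [Ro], to $K$-theory [LS], to Chern–Schwartz–MacPherson (CSM) classes [FGX], and recently to equivariant quantum $K$-theory ([FGLX]; see also arXiv:2611.29505).

In types B, C and D, the best results I know are the following.

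* When both factors come from the same isotropic Grassmannian, Pieri rules are due to Hiller–Boe [HB], Pragacz–Ratajski [PR] and Buch–Kresch–Tamvakis [BKT]. Li–Ravikumar [LR] gave equivariant rules.
* For an arbitrary Schubert class of the flag variety, Bergeron–Sottile [BS] treated the special classes of the *maximal* isotropic Grassmannian, in types B and C, in ordinary cohomology.
* Kirillov–Maeno [KM] formulated the general *Pieri problem*: multiply an arbitrary Schubert class by one whose index has a unique reduced word. Their partial answer is an identity in a noncommutative algebra, for the elementary symmetric polynomials and for the complete ones of degree at most two. They note that it is not clear how to deduce the rules of [BS] and [PR] from it.

This paper gives positive rules for an arbitrary Schubert class, for every isotropic Grassmannian, in all three types, and for both families of special classes. The results are cohomological; $K$-theory and quantum cohomology are not treated.

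The method comes from Lenart and Sottile [LS], who follow a suggestion in [LSc]. One builds the special class a variable at a time by a transition recursion, applies the signed Monk formula for that variable, and cancels the negative terms to leave labelled Bruhat chains. We carry out this recursion in the graded Hecke algebra. With a suitable labelling, the chain operators commute with two parabolic actions, and the cancellation need only be checked on three Weyl group elements.

Parallel arrows go back to [BS]. Left Demazure operators are used for a similar purpose in [FGLX]. Expressing equivariant coefficients through localizations follows [Ro, LR].

### Notation

Let $I=\{\pm1,\dots,\pm n\}$. Let $V$ have basis $\varepsilon_c$ for $c\in I$, together with $\varepsilon_0$ in type B, and a form pairing $\varepsilon_c$ with $\varepsilon_{-c}$. The group $G$ is $SO_{2n+1}$ (type B), $Sp_{2n}$ (type C), or $SO_{2n}$ with $n\ge2$ (type D). Let $B,B^-,T$ be its upper triangular, lower triangular and diagonal subgroups, and let $X=G/B$.

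Let $W$ be the group of permutations of $I$ with $w(-c)=-w(c)$. The Weyl group of $G$ is $W$, or in type D its subgroup with an even number of sign changes. Its length function is $\ell$. The reflection $r_{ab}$ exchanges $a$ with $b$ and $-a$ with $-b$.

Let $-t_c$ be the weight of $\varepsilon_c$, so $t_{-c}=-t_c$. The positive roots are $t_b-t_a$ for $a<b$ and $a\ne-b$, together with $t_b$ (type B) or $2t_b$ (type C) for $b>0$. In $H_T^*(X)$ define:

* $\sigma_w$, the class of the closure of $B^-wB/B$;
* $\zeta_w$, the CSM class of $B^-wB/B$;
* $x_q$ for $q\in I$, the class with restrictions $x_q|_w=t_{w(q)}$.

Fix $1\le k\le n$ and put
$$K=n-k,\qquad J=\{-n,\dots,-K-1\},\qquad S_w=w(J).$$
We say that $w$ has the value $w(q)$ in position $q$. A value $c$ is *free* in $w$ if neither $c$ nor $-c$ lies in $S_w$.

Let $F$ be the tautological isotropic bundle of rank $k$. Its dual has Chern roots $x_q$, $q\in J$. Write $e_p$ and $h_p$ for the elementary and complete symmetric polynomials in these roots. In ordinary cohomology, $e_p=c_p(F^*)$ and $h_p=c_p(V/F)$ are the classes considered in [PR] and [BKT] respectively.

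### The rule

Define a labelled directed graph on $W$.

* For $a\in S_u$ and $b\notin S_u$ with $a<b$ and $a\neq-b$, there is an **arrow** $a\to b$ from $u$ to $r_{ab}u$. **Its label is whichever of $a,b$ has the larger absolute value.**
* For $b>0$ with $-b\in S_u$, there are $\kappa$ arrows $-b\to b$ from $u$ to $r_{-b,b}u$. In type B, $\kappa=2$ and the labels are $-b$ and $b$. In type C, $\kappa=1$ and the label is $b$. In type D, $\kappa=0$.
* For $c\in S_u$, there is a **loop** at $u$ with label $c$.

If $a$ and $-b$ are distinct elements of $S_u$ and $a<b$, then $a\to b$ and $-b\to-a$ are two different arrows. They have the same endpoints and opposite labels.

Every arrow goes up in the Bruhat order. A path is *saturated* if each of its arrows raises $\ell$ by exactly one. Its weight $\mathrm{wt}(\gamma)$ is the product of $t_c$ over its loops, where $c$ is the label of the loop.

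**Theorem 1.** *In $H_T^*(X)$,*
$$e_p\,\sigma_u=\sum_{\gamma\text{ strictly decreasing}}\mathrm{wt}(\gamma)\,\sigma_{\mathrm{end}(\gamma)},\qquad h_p\,\sigma_u=\sum_{\gamma\text{ weakly increasing}}\mathrm{wt}(\gamma)\,\sigma_{\mathrm{end}(\gamma)}.$$
*The sums run over saturated paths from $u$ with $p$ steps whose labels are monotone as indicated. The same formulas hold for the classes $\zeta_u$ if "saturated" is omitted.*

In ordinary cohomology one simply forbids loops.

In the orthogonal types $h_p$ need not be a Schubert class, so a refinement is needed. Let $U=\{c\in I:c\ge c_0\}$ with $c_0\in I$. In type D we exclude $c_0=-1$ and also allow $U=\{-1,2,\dots,n\}$. Let $E_U$ be the span of the $\varepsilon_c$ with $c\in U$, adding $\varepsilon_0$ in type B when $c_0<0$.

Put $d=|I\setminus U|$. Put $p=d-k+1$, except that $p=d-k$ in type D when $E_U$ is isotropic. For $p\geq1$, the *special Schubert variety*
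$$\Omega_U=\{F\cap E_U\ne0\}$$
has codimension $p$, and we call its class $\tau_p$. In type D with $p=K$ there are two such classes: $\tau_K$ for $U=\{1,\dots,n\}$, and $\tau'_K$ for $U=\{-1,2,\dots,n\}$.

A **Pieri path** is a loop-free path with strictly increasing labels. In types B and D, a Pieri path *flips* $j>0$ in either of two cases.

1. It contains an arrow $a\to b$ with label $\pm j$ such that $b$ is not free at the start of that arrow. The sign of the flip is the sign of the label.
2. It contains arrows $-j\to b$ and $a\to j$ with labels $-j$ and $j$. The sign of the flip is the sign of $a+b$.

The path is *positive* or *negative* according to the sign of the flip with smallest $j$. Section 4 shows that this sign is well defined and nonzero. A Pieri path from $u$ with no flip is *simple*. A simple path is *odd* or *even* according to the number of positive elements of $S_u\cup\{b: a\to b\text{ is an arrow of the path}\}$.

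**Theorem 2.** *Let $\ell(w)=\ell(u)+p$. In $H^*(X)$, the coefficient of $\sigma_w$ in $\tau_p\sigma_u$ is the number of Pieri paths from $u$ to $w$ with $p$ arrows, of the following kind.*

| Case | Paths counted |
|---|---|
| Type C; type B with $p\le K$; type D with $p<K$ | all |
| Types B and D with $p>K$ | positive |
| Type D, class $\tau_K$ | positive, or simple and odd |
| Type D, class $\tau_K'$ | positive, or simple and even |

Theorem 7 below is the equivariant version, in which every summand is a polynomial in the simple roots with nonnegative coefficients. Pullback from $G/P$ is injective and preserves Schubert classes, so the rules for Schubert classes also cover partial flag varieties.

**Example.** Take $n=3$, $k=2$ and $u=u(1)u(2)u(3)=\bar132$, where $\bar a=-a$. Then $S_u=\{\bar3,\bar2\}$. The saturated Pieri paths with two arrows are as follows.

| End | Paths |
|---|---|
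| $\bar23\bar1$ | $(\bar2\to\bar1,\ \bar1\to1)$ |
| $\bar3\bar12$ | $(\bar3\to\bar1,\ \bar1\to1)$ |
| $13\bar2$ | $(\bar2\to1,\ 1\to2)$ and $(\bar2\to\bar1,\ \bar1\to2)$ |
| $1\bar32$ | $(\bar3\to1,\ 1\to3)$ and $(\bar3\to\bar1,\ \bar1\to3)$ |
| $3\bar21$ | $(\bar3\to1,\ 1\to2)$ and $(\bar3\to1,\ \bar2\to\bar1)$ |

In type C, $\tau_2\sigma_u$ therefore has coefficients $1,1,2,2,2$. In type B, the arrow $\bar1\to1$ is doubled, each row has one positive path, and all five coefficients equal $1$.

## 2. Monk's formula in the graded Hecke algebra

We use the Chevalley formula for CSM classes, due to Su and Aluffi–Mihalcea–Schürmann–Su (see [MNS, Theorem 4.2]). For a linear form $\lambda$ in the $t_i$,
$$\lambda(x)\,\zeta_u=u(\lambda)\,\zeta_u-\sum_{\beta>0,\ s_\beta u>u}\langle u\lambda,\beta^\vee\rangle\,\zeta_{s_\beta u}.\tag{1}$$
The usual equivariant Chevalley formula for $\sigma_u$ is the same, with the sum restricted to $\ell(s_\beta u)=\ell(u)+1$.

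Let $R=\mathbb Q[t_1,\dots,t_n,z]$, and let $s_0=r_{-1,1}$ and $s_i=r_{i,i+1}$. The graded Hecke algebra $H$ is generated by $R$ and the group $W$, with $z$ central and
$$s_if=s_i(f)s_i+\frac{s_i(f)-f}{t_{i+1}-t_i}\quad(i\geq1),\qquad s_0f=s_0(f)s_0+\kappa\,\frac{s_0(f)-f}{2t_1}.$$
It is a free left $R$-module with basis $W$ [Lu]. We use the full group $W$ in type D too.

Moving $t_q$ through a reduced word for $w$ gives Monk's formula for one variable. With $c=w(q)$,
$$w\,t_q=t_c\,w+\sum_{b<c,\ w^{-1}(b)>q}\kappa_{bc}\,r_{bc}w-\sum_{b>c,\ w^{-1}(b)<q}\kappa_{bc}\,r_{bc}w.\tag{2}$$
Here $\kappa_{bc}=\kappa$ if $b=-c$, and $\kappa_{bc}=1$ otherwise.

For a polynomial $f$ in the $t_i$, define $C_{uw}(f)$ by $wf=\sum_uC_{uw}(f)\,u$. Then
$$f(x)\,\zeta_u=\sum_wC_{uw}(f)\,\zeta_w.\tag{3}$$
For linear $f$, this follows by comparing (1) and (2). It follows for all $f$ because $f\mapsto C(f)$ is a ring homomorphism. In type D we have $\kappa=0$, so the matrices $C(f)$ do not mix the two cosets of the Weyl group.

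Now let $f$ be homogeneous of degree $p$, and compute $C_{uw}(f)$ by iterating (1). A term that uses $i$ reflections has degree $p-i$ in $t$. It uses only Bruhat covers exactly when $i=\ell(w)-\ell(u)$. So the coefficient of $\sigma_w$ in $f(x)\sigma_u$ is the component of $C_{uw}(f)$ of degree $p-\ell(w)+\ell(u)$.

In the path sums of Theorem 1, this same component is the contribution of the saturated paths. It therefore suffices to prove Theorem 1 for the classes $\zeta_u$.

## 3. Proof of Theorem 1

We allow $0\le k\le n$. For $c\in I$, let $L_c$ be the left $R$-linear operator on $H$ given by
$$L_cw=\sum\mathrm{wt}(\text{step})\,u,$$
summed over all steps from some $u$ to $w$ that have label $c$. Put $f_k=\prod_{q\in J}(1+zt_q)$.

**Proposition 3.** *For every $w\in W$,*
$$w f_k=(1+zL_n)(1+zL_{n-1})\cdots(1+zL_{-n})\,w,\tag{4}$$
*with one factor for each element of $I$.*

The leftmost factor records the first step of a path. So the coefficient of $z^p$ in (4), together with (3), gives the formula for $e_p$. Inverting (4) as a power series in $z$ and replacing $z$ by $-z$ gives
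$$w\prod_{q\in J}(1-zt_q)^{-1}=(1-zL_{-n})^{-1}\cdots(1-zL_n)^{-1}w,$$
which is the formula for $h_p$. Thus Proposition 3 implies Theorem 1.

*Proof of Proposition 3.* We use induction on $n$. The case $n=0$ is trivial.

**The outer operators.** Let $(\kappa^-,\kappa^+)$ be $(1,1)$, $(0,1)$ and $(0,0)$ in types B, C and D respectively, and put $r=r_{-n,n}$. An arrow $a\to b$ ending at $w$ has $b\in S_w$ and $a\notin S_w$. Therefore
$$L_nw=\begin{cases}t_nw+\displaystyle\sum_{|a|<n,\ a\notin S_w}r_{an}w+\kappa^+rw&\text{if }n\in S_w,\\[2pt]0&\text{otherwise,}\end{cases}$$
$$L_{-n}w=\begin{cases}-t_nw&\text{if }-n\in S_w,\\[2pt]\displaystyle\sum_{|b|<n,\ b\in S_w}r_{-n,b}w+\kappa^-\,[n\in S_w]\,rw&\text{otherwise.}\end{cases}$$
Here $[n\in S_w]$ is $1$ if $n\in S_w$ and $0$ otherwise.

Let $W'\subset W$ be the stabilizer of $n$, and let $H'$ be the subalgebra generated by $R$ and $W'$. The element $t_n$ is central in $H'$. Since $S_{vw}=vS_w$, the displayed formulas give $L_{\pm n}(vw)=vL_{\pm n}(w)$ for $v\in W'$. Hence $L_n$ and $L_{-n}$ are left $H'$-linear.

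**The inner operators.** Let $A_k$ be the product in (4) without its first and last factors. For $q\in I$, let $\pi_q\in W$ have the value $-n$ in position $q$, with the values other than $\pm n$ in increasing order. Each $w\in W$ is uniquely $v\pi_q$ with $v\in W'$.

The steps in $A_k$ do not move $\pm n$. Deleting these two values turns them into the steps of the graph of rank $n-1$ with parameter $k'$, where $k'=k$ if $n$ is free and $k'=k-1$ otherwise. By induction,
$$A_k(v\pi_q)=v\,f'_{k'}\,\pi_q,\qquad\text{where } f'_m=\prod_{i=1}^m(1+zt_{-n+i}).\tag{5}$$
In particular, $A_k$ is left $H'$-linear.

**Reduction to three elements.** We have shown that both sides of (4) are left $H'$-linear in $w$.

Let $W_J$ be the stabilizer of the set $J$. It is generated by simple reflections that fix $f_k$, so it commutes with $f_k$ in $H$. Also $S_{wv}=S_w$ for $v\in W_J$, so $L_c(wv)=(L_cw)v$. Thus both sides of (4) commute with right multiplication by $W_J$.

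It now suffices to check one element in each double coset $W'wW_J$. There are at most three double cosets: $-n\in S_w$, or $n$ is free, or $n\in S_w$. We prove each case for all $k$ before passing to the next.

**Case 1: $-n\in S_w$.** On this double coset, the right side of (4) is $(1-zt_n)A_kw$. For $w=1$, formula (5) shows that this equals $(1-zt_n)f'_{k-1}=f_k$, as required. Consequently
$$\eta f_k=(1-zt_n)A_k\eta\quad\text{for all }\eta\in\operatorname{span}_R\{w:-n\in S_w\}.\tag{6}$$

**Case 2: $n$ is free.** Here $k<n$. Take $q=-K$ and $w=\pi_q$, and put
$$\Delta=L_{-n}w=\sum_{b\in S_w}r_{-n,b}w.$$
The transition recursion and Monk's formula (2) read
$$f_{k+1}=(1+zt_q)f_k,\qquad w(1+zt_q)=(1-zt_n)w-z\Delta.$$
Formula (6) applies to $w$ with parameter $k+1$, and to $\Delta$ with parameter $k$. Using (5) as well, we get
$$(1-zt_n)f'_k\,w=wf_{k+1}=(1-zt_n)\,wf_k-z(1-zt_n)A_k\Delta.$$
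Since $H$ is free over $R$, we may cancel $1-zt_n$. This gives
$$wf_k=f'_kw+zA_k\Delta=A_k(1+zL_{-n})w.$$
The operator $L_n$ kills every term here, so (4) holds.

**Case 3: $n\in S_w$.** Take $q=-K-1$ and $w=\pi_{-q}$, so that $w(q)=n$. Put
$$\Delta=\sum_{b\in S_w\setminus\{n\}}r_{-n,b}w.$$
For the parameter $k-1$, the value $n$ is free in $w$. Case 2 gives
$$wf_{k-1}=f'_{k-1}w+zA_{k-1}\Delta.$$
We multiply this on the right by $1+zt_q$ and use $f_k=f_{k-1}(1+zt_q)$.

Formula (6) applies to $\Delta$ with both parameters $k-1$ and $k$ (if $k=1$, then $\Delta=0$). Hence $(A_{k-1}\Delta)(1+zt_q)=A_k\Delta$. Monk's formula gives $wt_q=L_nw+\kappa^-rw$. Therefore
$$wf_k=(1+zL_n)(f'_{k-1}w)+z\kappa^-f'_{k-1}rw+zA_k\Delta.$$
On the other hand, $rw=\pi_q$, so (5) gives
$$A_k(1+zL_{-n})w=f'_{k-1}w+z\kappa^-f'_{k-1}rw+zA_k\Delta.$$
The operator $L_n$ kills the last two terms. Applying $1+zL_n$ therefore gives $wf_k$. ∎

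## 4. The structure of Pieri paths

Let $\gamma$ be a Pieri path, with $|\gamma|$ arrows. Its *middle vertex* $u_\circ$ is the vertex reached after all arrows with negative labels. The arrows whose labels have absolute value at most $j$ form a consecutive subpath $\gamma_j$ through $u_\circ$. They move only values of absolute value at most $j$. Define
$$N(\gamma)=S_{u_\circ}\cup\{\text{labels of }\gamma\}.$$

**Lemma 4.** *We have $|N(\gamma)|=k+|\gamma|$. As power series in $1/y$,*
$$\frac{\sigma_u}{\prod_{q\in J}(y-x_q)}=\sum_\gamma\frac{\sigma_{\mathrm{end}(\gamma)}}{\prod_{c\in N(\gamma)}(y-t_c)},\tag{7}$$
*where $\gamma$ runs over all saturated Pieri paths from $u$, including the empty one.*

*Proof.* An arrow with label $c>0$ puts $c$ into $S$. An arrow with label $c<0$ removes $c$ from $S$. So consecutive arrows have different labels, and deleting the loops from a weakly increasing path leaves a Pieri path $\gamma$.

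We determine where loops with label $c$ can be inserted into $\gamma$.

If $c$ is not a label, monotonicity allows exactly one vertex. The value $c$ does not move between that vertex and $u_\circ$. So insertion is possible exactly when $c\in S_{u_\circ}$.

If $c$ is a label, monotonicity allows the two ends of its arrow. The value $c$ lies in $S$ only at the end farther from $u_\circ$. So there is exactly one place to insert the loops, and $c\notin S_{u_\circ}$.

Thus the union defining $N(\gamma)$ is disjoint, and $\gamma$ contributes $z^{|\gamma|}\prod_{c\in N(\gamma)}(1-zt_c)^{-1}\sigma_{\mathrm{end}(\gamma)}$ to $\sum_p z^ph_p\sigma_u$. Now put $z=1/y$. ∎

For the rest of this section the type is B or D.

Consider an arrow $-j\to b$ with label $-j$. If $b$ is not free, then $j\in S$ after this arrow, and no arrow with label $j$ can follow. If $b$ is free, then $j$ is free after it. So the two cases in the definition of a flip are exclusive, and the first involves just one arrow with label $\pm j$. In either case, $-j\in S$ at the start of $\gamma_j$ and $j\in S$ at its end.

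A *run* at $u$ is a sequence $c_0<c_1<\dots<c_m$, with $m\ge0$, such that $c_0\in S_u$ and $c_1,\dots,c_m$ are free in $u$.

**Lemma 5.** *Simple Pieri paths from $u$ correspond bijectively to families of runs, one starting at each element of $S_u$, in which all entries have distinct absolute values. The path consists of the arrows $c_{i-1}\to c_i$ sorted by label, and $N(\gamma)$ is the set of all entries. In particular, $|\gamma|\le K$.*

*Proof.* Each arrow of a simple path exchanges the value in a position of $J$ with the value in a position $q$ satisfying $|q|\le K$, and does the same for the opposite positions. Its label occupies position $q$ at the end of the arrow nearer to $u_\circ$, and hence also at $u_\circ$.

The labels have distinct absolute values, so these positions $q$ do too. Thus each pair $\pm q$ is touched only once, and the arrow brings the original value $u(q)$ into $S$. The successive values in the positions of $J$ therefore form a family of runs as described.

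Conversely, the labels along a run are its entries in increasing order, omitting the entry of least absolute value. Different runs move disjoint sets of values. Sorting the arrows therefore gives a simple Pieri path, and the omitted entries form $S_{u_\circ}$. ∎

**Lemma 6.** *Every non-simple Pieri path is positive or negative. There is a sign-reversing involution $\gamma\mapsto\gamma^*$ on these paths that preserves both endpoints and the number of arrows. In type D, $N(\gamma^*)$ is obtained from $N(\gamma)$ by replacing one element $c$ by $-c\notin N(\gamma)$. Moreover, $|c|<j$ and $\pm j\in N(\gamma)$, where $j$ is the smallest flipped value.*

*Proof.* We change only the subpath $\gamma_j$. Let it start at $v$. Let $q\in J$ be the position of $-j$ at its start, and let $q'\in J$ be the position of $j$ at its end.

The subpath $\gamma_{j-1}$ is simple, so Lemma 5 describes it by runs. We keep the runs in positions other than $q,q'$. Their reflections commute with all the reflections considered below.

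**(a) The flip is an arrow $-j\to j$.** This occurs only in type B. Move this arrow to the other end of $\gamma_j$ and negate its label.

**(b) The flip has two arrows and $q=q'$.** Position $q$ holds successively
$$-j<d_1<\dots<d_s<j,$$
where the $d_i$ are free in $v$ and have distinct absolute values. Any other increasing sequence with the same set of absolute values also defines such a path.

The product of these reflections is the signed permutation
$$-j\mapsto j,\qquad d_s\mapsto d_{s-1}\mapsto\dots\mapsto d_1\mapsto-d_s.$$
The sign of the flip is that of $d_1+d_s$, which is nonzero. Replace $(d_1,\dots,d_s)$ by
$$(-d_s,d_1,\dots,d_{s-1})\ \text{ if }d_1+d_s>0,\qquad(d_2,\dots,d_s,-d_1)\ \text{ if }d_1+d_s<0.$$
The new sequence is increasing, gives the same signed permutation, and has the opposite sign. The two replacements are mutually inverse.

The positions considered here contribute $\pm j,d_1,\dots,d_s$ to $N(\gamma)$. So exactly one element of $N(\gamma)$ is negated.

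**(c) $q\ne q'$.** We encode the relevant part of the path by a sequence $g=(g_1,\dots,g_l)$ and an index $s$ with $0\le s\le l$. There are three possibilities.

* The flip has two arrows, $-j\to d_1$ and $c_m\to j$. The runs in positions $q$ and $q'$ are $d_1<\dots<d_s$ and $c_0<\dots<c_m$. Put $g=(d_s,\dots,d_1,-c_m,\dots,-c_0)$. Here $0<s<l$.
* The flip is a single arrow $-j\to d_1$, with $-d_1\in S_v$. It is followed by a run $d_1<\dots<d_s$. Put $g=(d_s,\dots,d_1)$. Here $s=l$.
* The flip is a single arrow $c_m\to j$. It is preceded by a run $c_0<\dots<c_m$. Put $g=(-c_m,\dots,-c_0)$ and $s=0$.

In each case $g_1,\dots,g_{l-1}$ are free in $v$, and $-g_l\in S_v$. The $|g_i|$ are distinct, less than $j$, and unused by the other runs. Finally,
$$g_1>\dots>g_s,\qquad g_{s+1}<\dots<g_l.\tag{8}$$
Conversely, by Lemma 5, each pair $(g,s)$ with these properties determines a unique such path.

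In all three cases the product of the reflections is the signed permutation with cycle
$$-j\mapsto g_1\mapsto\dots\mapsto g_l\mapsto-j.$$
It does not depend on $s$.

Let $g_\mu$ be the least entry of $g$. Exactly two indices satisfy (8), namely $s=\mu-1$ and $s=\mu$. The involution exchanges them.

The flip is positive if $s=0$, negative if $s=l$, and otherwise has the sign of $d_1+c_m=g_s-g_{s+1}$. So it is positive for $s=\mu-1$ and negative for $s=\mu$.

The contribution to $N(\gamma)$ is $\pm j,g_1,\dots,g_s,-g_{s+1},\dots,-g_l$. So exactly one element, $\pm g_\mu$, is negated.

In (a), (b) and (c), the endpoints of $\gamma_j$ and its number of arrows are preserved. The new path has the same smallest flipped value and falls under the same case. ∎

## 5. The special Schubert classes

For a rational function $\psi(y)$ and a set $N\subset I$, write
$$\psi[N]=\sum_{c\in N}\frac{\psi(t_c)}{\prod_{b\in N\setminus\{c\}}(t_c-t_b)}$$
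for the divided difference. Fix $U$, and let $\tau=[\Omega_U]\in H_T^{2p}(X)$. Put $\varphi(y)=\prod_{b\in I\setminus U}(y-t_b)$ and
$$\psi=\begin{cases}\varphi/2&\text{in type B with }E_U\text{ isotropic},\\ \varphi/(2y)&\text{in type D with }E_U\text{ isotropic},\\ \varphi&\text{otherwise.}\end{cases}$$

For a Pieri path $\gamma$, set $m(\gamma)=\psi[N(\gamma)]$, with one exception. In type D with $E_U$ isotropic and $\gamma$ non-simple, set
$$m(\gamma)=\begin{cases}\varphi[N(\gamma)\cup N(\gamma^*)]&\text{if }\gamma\text{ is positive},\\0&\text{if }\gamma\text{ is negative.}\end{cases}$$

**Theorem 7.** *In $H_T^*(X;\mathbb Q)$,*
$$\tau\,\sigma_u=\sum_\gamma m(\gamma)\,\sigma_{\mathrm{end}(\gamma)},$$
*summed over the saturated Pieri paths from $u$. Each $m(\gamma)$ is a polynomial in the simple roots with nonnegative coefficients, homogeneous of degree $p-|\gamma|$. The same formula holds for the classes $\zeta_u$ if "saturated" is omitted.*

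*Proof.* **The identity.** Let $Q$ be $\mathbb P(V)$ in type C, and the quadric of isotropic lines in types B and D. Let $Y=Q\cap\mathbb P(E_U)$. The fixed points of $Q$ are the lines $[\varepsilon_c]$ with $c\in I$. We claim that $[Y]$ restricts there to $\psi(t_c)$.

When $\psi=\varphi$, the variety $Y$ is a complete intersection of coordinate hyperplanes in $Q$, and the claim is immediate. Otherwise $Y=\mathbb P(E_U)$. Its normal weights in $Q$ at $[\varepsilon_c]$, for $c\in U$, are $t_c-t_b$ with $b\in I\setminus U$ and $b\neq-c$, together with $t_c$ in type B. Their product is $\psi(t_c)$. For $c\notin U$ both sides vanish. This proves the claim.

As in [BKT], the preimage of $Y$ under the fibration $\mathbb P(F)\to Q$ maps birationally onto $\Omega_U\subset X$. Localization along the fibres of $\mathbb P(F)\to X$ gives
$$\tau|_w=\psi[S_w].\tag{9}$$

Restrict (7) to any fixed point, where it becomes an identity of rational functions of $y$. Apply $\sum_{c\in I}\psi(t_c)\operatorname{Res}_{y=t_c}$ to both sides. By (9),
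$$\tau\sigma_u=\sum_\gamma\psi[N(\gamma)]\,\sigma_{\mathrm{end}(\gamma)}.$$

In the exceptional case, pair $\gamma$ with $\gamma^*$. The involution preserves saturation, since it preserves endpoints and length. Lemma 6 and the identity
$$\frac1{y-t_c}+\frac1{y+t_c}=\frac{2y}{(y-t_c)(y+t_c)}$$
give $\psi[N(\gamma)]+\psi[N(\gamma^*)]=\varphi[N(\gamma)\cup N(\gamma^*)]$. This proves the formula. The proofs of (7) and of this formula apply unchanged to $\zeta_u$.

**Positivity of $\varphi[N]$.** List the $t_a$ with $a\in N\cap U$ as $y_1,\dots,y_s$. List the $t_b$ with $b\in I\setminus(N\cup U)$ as $\xi_1,\dots,\xi_l$. Both orders are arbitrary.

After cancelling common factors, $\varphi[N]$ is the divided difference of $\prod_i(y-\xi_i)$ at $y_1,\dots,y_s$. Put $\delta=l-s+1=d+1-|N|$. Then $\varphi[N]=0$ if $\delta<0$, and otherwise
$$\varphi[N]=\sum_{1\le i_1\le\dots\le i_\delta\le s}\ \prod_{\nu=1}^{\delta}\bigl(y_{i_\nu}-\xi_{i_\nu+\nu-1}\bigr).\tag{10}$$
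This standard formula follows by induction on $l$ from the Leibniz rule
$$\bigl(P\cdot(y-\xi)\bigr)[y_1,\dots,y_s]=(y_s-\xi)\,P[y_1,\dots,y_s]+P[y_1,\dots,y_{s-1}].$$

Each factor in (10) is $t_a-t_b$ with $a\in U$ and $b\notin U$. This is a sum of positive roots, unless the type is D and $\{a,b\}=\{\pm1\}$. (In type D, use $2t_a=(t_a-t_1)+(t_a+t_1)$ for $a\geq 2$.)

The bad factor can occur only when $E_U$ is maximal isotropic. In that case we use $\varphi[N]$ only for $N=N(\gamma)\cup N(\gamma^*)$. This set contains $\pm j$ and $\pm c$ by Lemma 6, so $s\ge2$ and $\delta<l$. If both $t_1$ and $t_{-1}$ occur in the lists, make them $y_1$ and $\xi_l$. The factor $y_1-\xi_l$ then does not occur in (10).

**Simple paths in type D with $E_U$ isotropic.** These are the only remaining terms. By Lemma 5, $N=N(\gamma)$ indexes an isotropic coordinate subspace, so $|N|\le n\le d$.

If $|N|<d$, apply (9) with $|N|$ in place of $k$. It shows that $\psi[N]$ is the restriction of a Schubert class of an orthogonal Grassmannian to a fixed point. The Andersen–Jantzen–Soergel–Billey formula [Bi] writes any such restriction as an explicit sum of products of positive roots.

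If $|N|=d=n$, write $\psi$ as $\varphi(0)/(2y)$ plus a polynomial of degree $n-1$ with leading coefficient $1/2$. Since $(1/y)[N]=-1/\prod_{c\in N}(-t_c)$, we get
$$\psi[N]=\frac12\left(1-\frac{\prod_{b\in I\setminus U}t_b}{\prod_{c\in N}t_c}\right)=\frac{1-(-1)^{|N\cap U|}}2\in\{0,1\}.\tag{11}$$

In every case the degree is $p-|\gamma|$, because $|N(\gamma)|=k+|\gamma|$. ∎

*Proof of Theorem 2.* Set $t=0$ in Theorem 7. Only paths with $|\gamma|=p$ survive, and for these (10) has $\delta=0$ and equals $1$.

If $\psi=\varphi$, every path contributes $1$. This gives the first row of the table.

In type B with $p>K$, every path contributes $1/2$. By Lemma 5 none is simple, and by Lemma 6 exactly half are positive.

In type D with $p\ge K$, a positive path contributes $1$ and a negative path contributes $0$. Simple paths occur only for $p=K$. By (11), such a path contributes $1$ exactly when $|N(\gamma)\cap U|$ is odd. The set $N(\gamma)$ contains exactly one of $\pm1$. So this condition selects the odd paths for $\tau_K$ and the even paths for $\tau'_K$. ∎

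## 6. The Pieri problem

Consider $k=n$ in type B or D. No value is free. Each Bruhat cover that changes $S$ carries two arrows, with labels $\pm j$; call $j$ the *level* of the cover. A chain supports a positive Pieri path exactly when its levels are distinct and have no peak, and that path is then unique. So $\tau_p$ counts these chains. This recovers the type B rule of [BS] and gives its type D analogue.

The elements with a unique reduced word can be read off from the Dynkin diagram. Up to the diagram automorphism in type D, their Schubert classes are all among the $e_p$, $\tau_p$ and $\tau_K'$, with one exception. This is the class $\sigma_{(2,1)}$ of the maximal isotropic Grassmannian, with reduced word $s_0s_1s_0$ in types B and C, and $s_1s_2r_{-1,2}$ in type D.

In types B and D we have $\sigma_{(2,1)}=\tau_1^3-\tau_3$, with $\tau_3=0$ if it is out of range. So this class counts exactly those three-step chains of such covers that $\tau_3$ does not count. Type C follows from the standard identity $\sigma_w^C=2^{\#\{i>0\,:\,w(i)<0\}}\sigma_w^B$ (see [BS]).

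Together with the known type A rule, Theorems 1 and 2 therefore give a positive solution of the Pieri problem of [KM] for every classical Weyl group.
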